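\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title{A linear dichotomy for coarse and uniform embeddings into super-reflexive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\NORM}[1]{\Big\lVert#1\Big\rVert}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\eps}{\epsilon}
\newcommand{\inv}{^{-1}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{quest}[thm]{Question}

\begin{document}

\begin{abstract}
An infinite-dimensional Banach space that embeds coarsely or uniformly into a super-reflexive space $E$ has an infinite-dimensional subspace which either has an unconditional basis or is crudely finitely representable in $L^2(E)$. Up to passing to subspaces, this characterises embeddability into super-reflexive spaces in linear terms. It also gives a metric characterisation of the spaces of finite cotype that contain an unconditional basic sequence. The same method shows that embeddings into reflexive spaces cannot always be made equivariant. We conclude by answering a fixed point question of C. Rosendal.
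\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The subject of this paper is the linear structure that survives a coarse or uniform embedding of one Banach space into another. If the embedding is bi-Lipschitz for large distances, the theorem of M. Ribe \cite{ribe} says that the domain is crudely finitely representable in the target. For general embeddings this is far from true, since $\ell^1$ already embeds into $\ell^2$. That embedding is defined one coordinate at a time and so depends on an unconditional basis. We shall show that, for super-reflexive targets and up to passing to subspaces, unconditionality is the only reason why a conclusion of Ribe's kind can fail.

We first fix some terminology. All Banach spaces are real, the domain $X$ of an embedding or a cocycle is infinite-dimensional, and a {\em subspace} of $X$ is always closed and infinite-dimensional. To a map $\sigma\colon X\to E$ between Banach spaces we attach the moduli
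$$
\tilde\kappa_\sigma(t)=\inf_{\norm{x-y}=t}\norm{\sigma(x)-\sigma(y)},\qquad
\theta_\sigma(t)=\sup_{\norm{x-y}\leqslant t}\norm{\sigma(x)-\sigma(y)}.
$$
The map is a {\em coarse embedding} if $\theta_\sigma$ is finite and $\tilde\kappa_\sigma(t)\to\infty$ as $t\to\infty$. It is a {\em uniform embedding} if it is injective and both $\sigma$ and $\sigma\inv$ are uniformly continuous. We call it {\em sublinear} if $\theta_\sigma(t)/t\to0$ as $t\to\infty$. A {\em snowflake} of $X$ is a metric space $(X,\norm{x-y}^\alpha)$ with $0<\alpha<1$. Finally, $X$ is {\em crudely finitely representable} in $E$ if, for some $K$, each finite-dimensional linear subspace of $X$ embeds $K$-isomorphically into $E$, and {\em finitely representable} if every $K>1$ works. We write $L^2(E)$ for $L^2([0,1],E)$.

For Hilbert targets the picture is complete. By I. Aharoni, B. Maurey and B. S. Mityagin \cite{AMM} and N. L. Randrianarivony \cite{randrianarivony}, the Banach spaces that embed are the linear subspaces of $L^0$. For superstable targets, Y. Raynaud \cite{raynaud} obtained a copy of some $\ell^p$ from a uniform embedding, and B. Braga and A. Swift \cite{braga-swift} obtained an $\ell^p$ spreading model from a coarse embedding. For general super-reflexive targets, the domain has finite cotype by M. Mendel and A. Naor \cite{mendel-naor}. Also, N. J. Kalton \cite{kalton} showed that a uniformly embeddable space of non-trivial type is itself super-reflexive.

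In his study of equivariant embeddings, C. Rosendal \cite{rosendal} proved that a Banach space which embeds uniformly into the {\em ball} of a super-reflexive space contains some $\ell^p$. In Section 8 of that paper he discusses the corresponding problem for unbounded embeddings.

\begin{quest}\label{question}
Which subspaces must $X$ contain if it embeds coarsely or uniformly into a super-reflexive space?
\end{quest}

The natural guess, that $X$ contains $\ell^1$ or a super-reflexive subspace, is wrong, because Braga \cite{braga} embedded Tsirelson's space into a super-reflexive space. This led Rosendal to expect at most an asymptotic regularity property. Our main result shows that there is a structure theorem for actual subspaces.

\begin{thm}\label{intro:main}
Suppose $X$ embeds coarsely or uniformly into a super-reflexive space $E$. Then $X$ has a subspace that either has an unconditional basis or is crudely finitely representable in $L^2(E)$. If the embedding is sublinear, then $X$ contains an unconditional basic sequence.
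\end{thm}

The hypothesis is inherited by subspaces, so the conclusion holds inside every subspace of $X$. It also has a converse, and Question \ref{question} therefore has an exact answer.

\begin{cor}\label{intro:characterisation}
The following conditions on a Banach space $X$ are equivalent.
\begin{enumerate}
\item Some subspace of $X$ embeds coarsely into a super-reflexive space.
\item Some subspace of $X$ embeds uniformly into a super-reflexive space.
\item Some subspace of $X$ is super-reflexive, or has both an unconditional basis and finite cotype.
\end{enumerate}
\end{cor}

The sublinear case lets us recognise unconditional basic sequences from the metric.

\begin{cor}\label{intro:snowflake}
The following conditions on a Banach space $X$ of finite cotype are equivalent.
\begin{enumerate}
\item $X$ contains an unconditional basic sequence.
\item A snowflake of some subspace of $X$ has a bi-Lipschitz embedding into a super-reflexive space.
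\item Some subspace of $X$ embeds coarsely or uniformly into a Banach lattice of finite cotype.
\end{enumerate}
\end{cor}

For linear embeddings, the implication from (3) to (1) is due to T. Figiel, W. B. Johnson and L. Tzafriri \cite{FJT}. As an example, the uniformly convex hereditarily indecomposable space of V. Ferenczi \cite{ferenczi} has no snowflake in any super-reflexive space. It also embeds neither coarsely nor uniformly into any Banach lattice of finite cotype.

Behind Theorem \ref{intro:main} lies a statement in which the target is arbitrary and only one distance has to be kept from collapsing.

\begin{thm}\label{intro:trichotomy}
Let $\sigma\colon X\to E$ be a uniformly continuous map between Banach spaces with $\tilde\kappa_\sigma(r)>0$ for some $r>0$. Then $X$ has a subspace $Y$ with one of the following properties.
\begin{enumerate}
\item $Y$ is crudely finitely representable in $L^2(E)$.
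\item $Y$ has an unconditional basis.
\item $Y$ embeds uniformly into the unit ball of a space finitely representable in $L^2(E)$.
\end{enumerate}
\end{thm}

The proof starts from Rosendal's theorem that $\sigma$ can be replaced by a cocycle $b$ for an isometric representation $\pi$ of $(X,+)$. Alternative (3) arises when $\pi$ detects the topology of a subspace. Otherwise we find a basic sequence along which $b$ is almost a sum of functions of one coordinate each. Averaging $\pi$ along a coordinate replaces the corresponding summand by a linear one and hardly moves the others. It follows that all coordinate projections are bounded modulo a single linear operator, and this gives (1) or (2).

Our next result concerns equivariance itself. By \cite{rosendal}, a separable Banach space that embeds uniformly into a Hilbert or a super-reflexive space has a coarsely proper affine isometric action on a space of the same kind. The reflexive case was left open there, and it turns out to be different.

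\begin{thm}\label{intro:reflexive}
Let $Y$ be an infinite-dimensional separable reflexive space with no unconditional basic sequence, for instance the space of W. T. Gowers and B. Maurey \cite{GM}. Then $\ell^1(Y)$ has a simultaneously coarse and uniform embedding into a reflexive space, but no coarsely proper continuous affine isometric action on a reflexive space.
\end{thm}

The last section is independent of the others. Rosendal showed that affine isometric actions of the isometry group of the rational Urysohn space $\Q\U$ on reflexive spaces have fixed points. The final question of \cite{rosendal} asks whether this persists for continuous affine actions that are not isometric.

\begin{thm}\label{intro:fixed}
If ${\rm Isom}(\Q\U)$, with the permutation group topology, acts continuously by affine maps on a reflexive Banach space, then it fixes a point.
\end{thm}

\section{Cocycles and uniformly continuous approximations}\label{sec:prelim}
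Let $\pi\colon X\curvearrowright E$ be a strongly continuous isometric linear representation of the additive group of $X$. A {\em continuous cocycle} for $\pi$ is a continuous map $b\colon X\to E$ with
$$
b(x+y)=b(x)+\pi(x)b(y).
$$
Equivalently, $\xi\mapsto\pi(x)\xi+b(x)$ is a continuous affine isometric action. The action is {\em coarsely proper} if $b$ is a coarse embedding.

We have $\norm{b(x)-b(y)}=\norm{b(x-y)}$, so $b$ is uniformly continuous and bounded on bounded sets. Because $X$ is abelian, we also have
\begin{equation}\label{symmetry}
(\pi(x)-I)b(y)=(\pi(y)-I)b(x).
\end{equation}
The closed linear span of $b[X]$ is $\pi$-invariant. When $X$ is separable, we may therefore assume that $E$ is separable.

Two known results will be used. The first is the case of Banach spaces, with $p=2$, of the main theorem of Section 7 in \cite{rosendal}.

\begin{thm}[C. Rosendal]\label{averaging}
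Let $\sigma\colon X\to E$ be a uniformly continuous map between Banach spaces, with $X$ separable. Then there are a space $V$ finitely representable in $L^2(E)$ and a continuous cocycle $b\colon X\to V$ such that
$$
\tilde\kappa_\sigma(\norm x)\leqslant\norm{b(x)}\leqslant\theta_\sigma(\norm x)\qquad(x\in X).
$$
\end{thm}

A representation $\pi$ is {\em topologically faithful} if it is a homeomorphism onto its image in the strong operator topology. A Polish group with such a representation on a separable reflexive space has a compatible left-invariant stable metric \cite{BBF}. Together with Th\'eor\`eme 4.1 of \cite{raynaud}, this gives the second result; see also Section 8 of \cite{rosendal}.

\begin{thm}[I. Ben Yaacov, A. Berenstein, S. Ferri; Y. Raynaud]\label{stable}
If an infinite-dimensional separable Banach space has a topologically faithful isometric linear representation on a separable reflexive space, then it contains an isomorphic copy of $\ell^p$ for some $1\leqslant p<\infty$.
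\end{thm}

Theorem \ref{averaging} requires uniform continuity, and by Naor \cite{naor} a map that is Lipschitz for large distances need not be close to a uniformly continuous one. For super-reflexive targets there is no such difficulty. The argument is a weighted form of the classical proof that Chebyshev centres in uniformly convex spaces vary uniformly continuously (compare Chapter 1 of \cite{BL}).

\begin{prop}\label{approximation}
Let $(M,d)$ be a metric space and $E$ a super-reflexive space. Suppose that $\sigma\colon M\to E$ satisfies $\norm{\sigma(x)-\sigma(y)}\leqslant Ld(x,y)+L$ for some $L>0$. Then there is a uniformly continuous map $\tau\colon M\to E$ with $\sup_x\norm{\sigma(x)-\tau(x)}<\infty$.
\end{prop}

\begin{proof}
After renorming, $E$ is uniformly convex. For $x\in M$ and $v\in E$, put
$$
\Phi_x(v)=\sup_{y\in M}\big(\norm{\sigma(y)-v}-2Ld(x,y)\big).
$$
This is a convex $1$-Lipschitz function of $v$, and
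$$
\Phi_x(v)\geqslant\norm{\sigma(x)-v},\qquad \Phi_x(\sigma(x))\leqslant L,\qquad |\Phi_x-\Phi_{x'}|\leqslant2Ld(x,x').
$$
By reflexivity, $\Phi_x$ attains its minimum at some point $\tau(x)$, and $\norm{\sigma(x)-\tau(x)}\leqslant L$.

Suppose that $d(x,x')\leqslant1$ and that $v=\tau(x)$ and $v'=\tau(x')$ satisfy $\norm{v-v'}\geqslant\eps>0$. The points $v$, $v'$ and $w=\frac{v+v'}2$ lie within $3L$ of $\sigma(x)$. If $d(x,y)>5$, then $\norm{\sigma(y)-w}-2Ld(x,y)\leqslant-L$. Since $\Phi_x(w)\geqslant0$, such $y$ do not contribute to $\Phi_x(w)$. If $d(x,y)\leqslant5$, then $v$ and $v'$ lie within $9L$ of $\sigma(y)$, and uniform convexity gives
$$
\norm{\sigma(y)-w}\leqslant\max\{\norm{\sigma(y)-v},\norm{\sigma(y)-v'}\}-\delta,
$$
where $\delta>0$ depends only on $\eps$, $L$ and $E$. Moreover,
$$
\Phi_x(v')\leqslant\Phi_{x'}(v')+2Ld(x,x')\leqslant\Phi_{x'}(v)+2Ld(x,x')\leqslant\Phi_x(v)+4Ld(x,x').
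$$
Hence $\Phi_x(v)\leqslant\Phi_x(w)\leqslant\Phi_x(v)+4Ld(x,x')-\delta$, that is, $d(x,x')\geqslant\delta/4L$. So $\tau$ is uniformly continuous.
\end{proof}

Every coarse embedding defined on a Banach space satisfies the hypothesis, with $L=\theta_\sigma(1)+1$.

\section{Linear and unconditional parts of a cocycle}\label{sec:structure}
In this section, $\pi\colon X\curvearrowright E$ is a strongly continuous isometric linear representation on a separable Banach space. We begin with sequences on which $\pi$ becomes trivial.

\begin{defi}
A sequence $(x_k)$ in $X$ is {\em $\pi$-null} if, for all $\xi\in E$ and $L>0$,
$$
\lim_{k\to\infty}\sup_{|t|\leqslant L}\norm{\pi(tx_k)\xi-\xi}=0.
$$
\end{defi}

As the operators $\pi(x)$ are isometries, the convergence is then uniform for $\xi$ in any norm-compact set.

To control all the multiples $tx$ at once, we use the representation $\hat\pi\colon X\curvearrowright L^2(E)$ given by
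$$
(\hat\pi(x)F)(t)=\pi(tx)F(t).
$$
It is isometric, and it is strongly continuous by dominated convergence.

\begin{lemme}\label{null sequence}
Either $\hat\pi$ is topologically faithful on a finite-codimensional subspace of $X$, or $X$ contains a normalised $\pi$-null basic sequence with basis constant at most $2$.
\end{lemme}

\begin{proof}
Assume that the first alternative fails and let $Z\subseteq X$ have finite codimension. The strong operator topology on the isometry group of $L^2(E)$ is metrisable. So there are $z_k\in Z$ with $\inf_k\norm{z_k}>0$ and $\hat\pi(z_k)\to I$.

Fix $\xi\in E$ and put $\omega_k(t)=\norm{\pi(tz_k)\xi-\xi}$. Applying $\hat\pi(z_k)$ to the constant function $\xi$, we get $\int_0^1\omega_k\to0$. Each $\omega_k$ is even and subadditive, so $\omega_k(t)\leqslant\omega_k(s)+\omega_k(s+t)$. Integration over $s\in[0,\frac12]$ yields
$$
\omega_k(t)\leqslant4\int_0^1\omega_k(s)\,ds\qquad(0\leqslant t\leqslant\tfrac12).
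$$
By subadditivity, $\omega_k\to0$ uniformly on every bounded interval. Thus $(z_k/\norm{z_k})$ is a normalised $\pi$-null sequence in $Z$.

Now let $(\xi_j)$ be dense in $E$. In Mazur's construction of a basic sequence with constant at most $2$, the $n$th vector may be any unit vector of a finite-codimensional subspace determined by the earlier ones. By the above, we can choose it to satisfy $\norm{\pi(tx_n)\xi_j-\xi_j}\leqslant1/n$ for all $j\leqslant n$ and $|t|\leqslant n$. The resulting sequence is $\pi$-null.
\end{proof}

The next lemma is the central step. It is stated for countably many $\pi$-null sequences, as this is needed in Section \ref{sec:reflexive}. Given a basic sequence $(y_n)$, a finite linear combination $y=\sum_na_ny_n$ and $A\subseteq\N$, we write $y_A=\sum_{n\in A}a_ny_n$.

\begin{lemme}\label{key}
Let $b\colon X\to E$ be a continuous cocycle for $\pi$ with $\inf_{\norm x=1}\norm{b(x)}>0$. Let $(x_k)$ be a normalised basic sequence with basis constant at most $2$. Let $I_1,I_2,\ldots\subseteq\N$ be infinite sets, not necessarily distinct, such that each $(x_k)_{k\in I_n}$ is $\pi$-null.

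Then there are $k_1<k_2<\ldots$ with $k_n\in I_n$ such that the following holds for $y_n=x_{k_n}$. There are a bounded linear operator $T\colon[y_n]_n\to E$ and a constant $K$ with
\begin{equation}\label{main inequality}
\norm{y_A}\leqslant K\big(\norm y+\norm{Ty_A}\big)
\end{equation}
for all $y\in{\rm span}(y_n)$ and $A\subseteq\N$. If $b$ is sublinear, then also $Ty_n\to0$.
\end{lemme}

\begin{proof}
Set
$$
c=\inf_{\norm x=1}\norm{b(x)},\qquad B=\sup_{\norm x\leqslant1}\norm{b(x)},\qquad\eps=\frac c{20},\qquad L_n=\frac{2^{n+1}B}\eps\geqslant1.
$$
Suppose that $y_1,\ldots,y_{n-1}$ have been chosen. The set $\{b(sy_m):m<n,\ |s|\leqslant L_m\}$ is compact. So any sufficiently large $k_n\in I_n$ gives
\begin{equation}\label{independence}
\norm{(\pi(ty_n)-I)b(sy_m)}\leqslant\eps2^{-m-n}\qquad(|s|\leqslant L_m,\ |t|\leqslant L_n)
\end{equation}
for all $m<n$. By the symmetry \eqref{symmetry}, the completed sequence satisfies \eqref{independence} for all $m\neq n$.

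Define commuting contractions $M_n$ on $E$ and vectors $v_n\in E$ by
$$
M_n\xi=\frac1{L_n}\int_0^{L_n}\pi(ty_n)\xi\,dt,\qquad v_n=\frac{b(L_ny_n)}{L_n}.
$$
Let $T$ be the linear map on ${\rm span}(y_n)$ with $Ty_n=v_n$. If $b$ is sublinear, then $v_n\to0$.

We first show that $M_n$ linearises $b$ along $y_n$. For $|a|\leqslant1$, the cocycle equation gives
\[\begin{split}
M_nb(ay_n)
&=\frac1{L_n}\int_0^{L_n}\big(b((t+a)y_n)-b(ty_n)\big)\,dt\\
&=\frac1{L_n}\int_0^a\big(b((L_n+s)y_n)-b(sy_n)\big)\,ds
=\int_0^a\pi(sy_n)v_n\,ds.
\end{split}\]
By \eqref{symmetry}, for $|s|\leqslant1$ we have
$$
\norm{\pi(sy_n)v_n-v_n}=\frac{\norm{(\pi(L_ny_n)-I)b(sy_n)}}{L_n}\leqslant\frac{2B}{L_n}=\eps2^{-n}.
$$
Consequently,
\begin{equation}\label{linearise}
\norm{M_nb(ay_n)-av_n}\leqslant\eps2^{-n}\qquad(|a|\leqslant1).
\end{equation}

Now let $y=\sum_{n=1}^Na_ny_n$ with all $|a_n|\leqslant1$, and let $A\subseteq\{1,\ldots,N\}$. Put $\xi_n=b(a_ny_n)$ and $M_A=\prod_{n\in A}M_n$. For $m\neq n$, estimate \eqref{independence} shows that each of the contractions $\pi(a_my_m)$ and $M_m$ moves $\xi_n$ by at most $\eps2^{-m-n}$. A product of such operators with distinct indices $m\neq n$ therefore moves $\xi_n$ by at most $\eps2^{-n}$. Since
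$$
b(y_A)=\sum_{n\in A}\Big(\prod_{m\in A,\ m<n}\pi(a_my_m)\Big)\xi_n,
$$
and likewise for $b(y)$, we obtain
\begin{equation}\label{additive}
\NORM{b(y_A)-\sum_{n\in A}\xi_n}\leqslant\eps,\qquad\NORM{b(y)-\sum_{n=1}^N\xi_n}\leqslant\eps.
\end{equation}
For the same reason, $\norm{M_A\xi_n-\xi_n}\leqslant\eps2^{-n}$ when $n\notin A$. When $n\in A$, we write $M_A=M_nM_{A\setminus\{n\}}$ and use \eqref{linearise} to get $\norm{M_A\xi_n-a_nv_n}\leqslant2\eps2^{-n}$. Summing these estimates and using \eqref{additive}, we find
\begin{equation}\label{averaged}
\NORM{M_Ab(y)-Ty_A-\sum_{n\leqslant N,\ n\notin A}\xi_n}\leqslant3\eps.
\end{equation}
Together, \eqref{additive} and \eqref{averaged} show that $b(y_A)-Ty_A$ lies within $5\eps$ of $(I-M_A)b(y)$. Hence
\begin{equation}\label{suppression}
\norm{b(y_A)}\leqslant2\norm{b(y)}+\norm{Ty_A}+5\eps.
\end{equation}

Choose $0<\delta\leqslant\frac14$ so that $\norm{b(x)}\leqslant c/8$ whenever $\norm x\leqslant\delta$. The coefficient functionals of $(y_n)$ have norm at most $4$, so the above applies to every $y\in{\rm span}(y_n)$ with $\norm y\leqslant\delta$. Taking $A=\{1,\ldots,N\}$ in \eqref{averaged}, we get $\norm{Ty}\leqslant c/8+3\eps$ for all such $y$. Thus $T$ is bounded.

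Finally, \eqref{main inequality} is homogeneous in $y$, so we may assume that $\norm{y_A}=1$. Then either $\norm y>\delta$, or \eqref{suppression} gives $c\leqslant\frac c4+\norm{Ty_A}+\frac c4$. In both cases, \eqref{main inequality} holds with $K=\max\{1/\delta,2/c\}$.
\end{proof}

A cocycle with values in a reflexive space is the sum of a linear operator into the invariant vectors and an almost coboundary; see \cite{BRS} and Section 4 of \cite{rosendal}. The operator $T$ is in general not a restriction of that linear part. It describes $b$ along $y_n$ at a scale $L_n$ fixed {\em before} $y_n$ is chosen, and it is this order of choices that makes \eqref{independence} possible.

\begin{thm}\label{cocycle theorem}
Let $X$ and $E$ be separable and let $b\colon X\to E$ be a continuous cocycle with $\inf_{\norm x=r}\norm{b(x)}>0$ for some $r>0$. Then $X$ has a subspace $Y$ with one of the following properties.
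\begin{enumerate}
\item $Y$ is isomorphic to a subspace of $E$.
\item $Y$ has an unconditional basis.
\item $Y$ has a topologically faithful isometric linear representation on $L^2(E)$.
\end{enumerate}
If $b$ is sublinear, we can obtain (2) or (3). If $E$ is reflexive, every $Y$ satisfying (3) has a subspace satisfying (2).
\end{thm}

\begin{proof}
Replacing $b(x)$ and $\pi(x)$ by $b(rx)$ and $\pi(rx)$, we may take $r=1$. Assume that no subspace satisfies (3). Lemma \ref{null sequence} provides a $\pi$-null basic sequence, and we apply Lemma \ref{key} to it with all $I_n=\N$.

If $T$ is bounded below on some tail $[y_n]_{n\geqslant N}$, then that tail satisfies (1). This cannot happen for sublinear $b$, since then $Ty_n\to0$.

Otherwise, there is a normalised block sequence $(z_k)$ of $(y_n)$ with $\norm{Tz_k}\leqslant2^{-k}/8K$. Its basis constant is at most $2$, so $\norm{Tz}\leqslant\norm z/2K$ for all $z$ in its span. Let $z$ be a finite linear combination of the $z_k$, and let $z'$ be obtained by deleting some of its terms. Then $z'$ is a coordinate projection of $z$ with respect to $(y_n)$, so \eqref{main inequality} gives
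$$
\norm{z'}\leqslant K\norm z+\tfrac12\norm{z'}.
$$
Thus $\norm{z'}\leqslant2K\norm z$, and $(z_k)$ is unconditional.

If $E$ is reflexive, then so is $L^2(E)$, and the last assertion follows from Theorem \ref{stable}.
\end{proof}

\section{Embeddability in super-reflexive spaces}\label{sec:super}
We now return to maps that are not assumed to be equivariant. In the next two proofs we pass to a subspace and assume that $X$ is separable.

\begin{proof}[Proof of Theorem \ref{intro:trichotomy}]
Let $b\colon X\to V$ be given by Theorem \ref{averaging}, with $V$ separable, and apply Theorem \ref{cocycle theorem}. Its first two alternatives give (1) and (2). In the third, a subspace $Y$ has a topologically faithful representation $\rho$ on $L^2(V)$. Let $(F_n)_{n\geqslant1}$ be dense in the unit sphere of $L^2(V)$, and map $y\in Y$ to $(2^{-n}\rho(y)F_n)_n$. The distance between the images of $y$ and $y'$ depends only on $y-y'$, and it tends to $0$ exactly when $\rho(y-y')\to I$. So this is a uniform embedding into the unit ball of $\ell^2(L^2(V))=L^2(V)$. That space is finitely representable in $L^2(L^2(E))=L^2(E)$.
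\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
By Proposition \ref{approximation}, we may assume that the embedding $\sigma$ is uniformly continuous, since a bounded perturbation preserves both coarse embeddings and sublinearity. We have $\tilde\kappa_\sigma(r)>0$ for some $r$. Let $b\colon X\to V$ be given by Theorem \ref{averaging}, with $V$ separable. Since $L^2(E)$ is super-reflexive, $V$ is reflexive. Also, $b$ is sublinear if $\sigma$ is. Both assertions now follow from Theorem \ref{cocycle theorem}.
\end{proof}

For the converse directions we use the lattice version of the usual embedding of $L^1$ into $L^2$. Braga's embedding of Tsirelson's space \cite{braga} rests on the same idea.

\begin{lemme}\label{lattice}
Let $E$ be a separable Banach lattice of finite cotype. Then there are a super-reflexive space $F$ and a map $\phi\colon E\to F$ with $\norm{\phi(x)-\phi(y)}=\norm{x-y}^{1/2}$.
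\end{lemme}

\begin{proof}
The lattice $E$ is $q$-concave for some $q<\infty$ and can be represented as a K\"othe function space on a probability space $\Omega$; see Sections 1.b and 1.f of \cite{LT}. Let $F$ be the Banach lattice of measurable functions $u$ on $\Omega\times\R$ with $\int_\R u(\cdot,s)^2\,ds\in E$, normed by
$$
\norm u=\NORM{\int_\R u(\cdot,s)^2\,ds}_E^{1/2}.
$$
It is $2$-convex by the triangle inequality in $E$. It is $2q$-concave by the $q$-concavity of $E$ and Minkowski's inequality. So $F$ is super-reflexive by Theorem 1.f.1 of \cite{LT}. The map $\phi(x)(\omega,s)=\mathbf 1_{\{s<x(\omega)\}}-\mathbf 1_{\{s<0\}}$ is as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:characterisation}]
A space with an unconditional basis is isomorphic to a Banach lattice, so (3) implies (1) and (2) by Lemma \ref{lattice}. Conversely, suppose that a subspace $Y$ embeds coarsely or uniformly into a super-reflexive space $E$. As $E$ has non-trivial type and finite cotype, $Y$ has finite cotype by \cite{mendel-naor}. Every space crudely finitely representable in $L^2(E)$ is super-reflexive, so Theorem \ref{intro:main} gives (3).
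\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:snowflake}]
Condition (1) implies (3) directly, and it implies (2) by Lemma \ref{lattice}. A bi-Lipschitz embedding of a snowflake is a sublinear uniform embedding, so (2) implies (1) by Theorem \ref{intro:main}.

Suppose finally that $\sigma\colon Y\to E$ is as in (3), with $Y$ separable. We may assume that $\sigma$ has separable range. This is automatic in the uniform case. In the coarse case, we precompose $\sigma$ with a map of $Y$ into a countable subset that moves points by at most $1$. Passing to a sublattice, we may then take $E$ separable. With $\phi$ as in Lemma \ref{lattice}, the map $\phi\sigma$ is a coarse or uniform embedding into a super-reflexive space, and $\theta_{\phi\sigma}(t)=O(\sqrt t)$ as $t\to\infty$. Theorem \ref{intro:main} again gives (1).
\end{proof}

These results concern subspaces. We have not obtained a linear criterion for the whole of $X$ to embed, and we do not know the answer to the following.

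\begin{prob}
If $X$ has no unconditional basic sequence and embeds coarsely into a super-reflexive space, must $X$ itself be super-reflexive?
\end{prob}

One may also try to weaken the assumption on the target. Finite cotype imposes no restriction on a separable domain, since L. Cheng and C. Liu \cite{cheng-liu} constructed a space of finite cotype that contains every separable metric space coarsely and uniformly. For uniform embeddings into spaces of non-trivial type, Theorem \ref{intro:trichotomy} reduces the matter to bounded maps.

\begin{prob}
If $X$ embeds uniformly into the unit ball of a space of non-trivial type, must $X$ contain an unconditional basic sequence?
\end{prob}

\section{Equivariance and reflexive spaces}\label{sec:reflexive}
Theorem \ref{intro:reflexive} follows from the two propositions of this section. The first also shows that super-reflexivity cannot be replaced by reflexivity in Corollary \ref{intro:snowflake}. Its proof follows the pattern of Kalton's embedding of stable metric spaces \cite{kalton}: one factors a weakly compact set through a reflexive space and then sums over scales.

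We use the following form of the Davis--Figiel--Johnson--Pe\l czy\'nski theorem \cite{DFJP}, due to B. Beauzamy \cite{beauzamy}. If $A_0\subseteq A_1$ are Banach spaces and the inclusion is weakly compact, then the real interpolation space $(A_0,A_1)_{\theta,2}$ is reflexive for $0<\theta<1$.

\begin{prop}\label{reflexive snowflake}
If $Y$ is reflexive, then the snowflake of $\ell^1(Y)$ with exponent $\frac12$ has a bi-Lipschitz embedding into a reflexive space.
\end{prop}

\begin{proof}
Give $B_{Y^*}$ its weak topology. Let $A_1$ be the space of continuous complex functions on $\Z\times B_{Y^*}$ vanishing at infinity, viewed as a real Banach space. With $h(s)=\max\{0,1-|s|\}$, define $g\colon Y\to A_1$ by
$$
g(y)(k,\eta)=h(\norm y-k)\,e^{2i\eta(y)}.
$$
This map is bounded and $3$-Lipschitz. If $\norm{y-z}\geqslant1$, choose $k$ with $h(\norm y-k)\geqslant\frac12$ and $\eta\in B_{Y^*}$ with $\eta(y-z)=1$. As $\cos2<0$, evaluation at $(k,\eta)$ gives $\norm{g(y)-g(z)}\geqslant\frac12$.

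We claim that $g[Y]$ is relatively weakly compact. Given a sequence $(y_n)$, we may pass to a subsequence and assume that either $\norm{y_n}\to\infty$, or else $\norm{y_n}\to r$ and $y_n\to y$ weakly. Then $g(y_n)$ converges pointwise to $0$ or to the function $h(r-k)e^{2i\eta(y)}$, respectively. Both limits belong to $A_1$, so the convergence is weak by dominated convergence. This proves the claim.

The closed absolutely convex hull of $g[Y]$ is therefore weakly compact. It is the unit ball of a Banach space $A_0\subseteq A_1$, and $Z=(A_0,A_1)_{3/4,2}$ is reflexive. For some constant $C$, the interpolation inequalities read
$$
C\inv\norm u_{A_1}\leqslant\norm u_Z\leqslant C\norm u_{A_0}^{1/4}\norm u_{A_1}^{3/4}\qquad(u\in A_0).
$$
After increasing $C$, we thus have $\norm{g(y)-g(z)}_Z\leqslant C\min\{1,\norm{y-z}^{3/4}\}$ for all $y,z$, and $\norm{g(y)-g(z)}_Z\geqslant C\inv$ when $\norm{y-z}\geqslant1$.

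Define $f\colon Y\to\ell^2(\Z,Z)$ by $f(y)=\big(2^{j/2}(g(2^{-j}y)-g(0))\big)_{j\in\Z}$. If $t=\norm{y-z}>0$, then
$$
C^{-2}\sum_{2^j\leqslant t}2^j\leqslant\norm{f(y)-f(z)}^2\leqslant C^2\Big(\sum_{2^j\leqslant t}2^j+t^{3/2}\sum_{2^j>t}2^{-j/2}\Big).
$$
Both bounds are comparable to $t$. Since $f(0)=0$, this also shows that $f$ is well defined. Applying $f$ in each coordinate gives the required map from $\ell^1(Y)$ to $\ell^2(\ell^2(\Z,Z))$.
\end{proof}

\begin{prop}\label{no cocycle}
Let $Y$ be an infinite-dimensional separable Banach space with no unconditional basic sequence. Then every continuous cocycle $b\colon\ell^1(Y)\to E$ with values in a reflexive space satisfies $\inf_{\norm x=r}\norm{b(x)}=0$ for all $r>0$.
\end{prop}

\begin{proof}
Suppose not. We may assume that $r=1$ and that $E$ is separable. Let $\pi$ be the underlying representation and $Y_i$ the $i$th summand of $\ell^1(Y)$. As $Y_i$ contains no $\ell^p$, Theorem \ref{stable} and Lemma \ref{null sequence} give a normalised $\pi$-null basic sequence in $Y_i$ with basis constant at most $2$.

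Interleave these sequences, preserving the order within each. Since they lie in different summands of an $\ell^1$-sum, the result is again basic with constant at most $2$. Lemma \ref{key} now gives a subsequence $(y_n)$ with infinitely many terms in every $Y_i$, along with $T$ and $K$ satisfying \eqref{main inequality}.

Let $N_i=\{n:y_n\in Y_i\}$. The sequence $(y_n)_{n\in N_i}$ is not unconditional. So there are $u_i$ in its linear span and $A_i\subseteq N_i$ with
$$
\norm{u_i}\leqslant\frac1{3K},\qquad\norm{(u_i)_{A_i}}=1.
$$
The vectors $w_i=T(u_i)_{A_i}$ form a bounded sequence in a reflexive space, which cannot be equivalent to the unit vector basis of $\ell^1$. Hence there is a finitely supported sequence $(\lambda_i)$ with $\sum_i|\lambda_i|=1$ and $\norm{\sum_i\lambda_iw_i}\leqslant\frac1{3K}$. For $y=\sum_i\lambda_iu_i$ and $A=\bigcup_iA_i$, we get
$$
1=\norm{y_A}\leqslant K\big(\norm y+\norm{Ty_A}\big)\leqslant\tfrac23,
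$$
a contradiction.
\end{proof}

In particular, $\ell^1(Y)$ in Theorem \ref{intro:reflexive} is an abelian, and hence amenable, Polish group that embeds coarsely into a reflexive space but does not do so equivariantly.

\section{A fixed point property for affine actions}\label{sec:fixed}
Let $G={\rm Isom}(\Q\U)$. The pointwise stabilisers $G_A$ of finite sets $A\subseteq\Q\U$ form a neighbourhood basis at the identity. Every countable metric space with rational distances embeds into $\Q\U$, and every isometry between finite subsets of $\Q\U$ extends to an element of $G$.

Fix $x_0\in\Q\U$. We need the fact that the action $G\curvearrowright\Q\U$ is coarsely proper (see Section 9 of \cite{rosendal}, or \cite{rosendal-book}). Explicitly, for every $R$ and every identity neighbourhood $V$, there are a finite set $S\subseteq G$ and $m\geqslant1$ with
\begin{equation}\label{bounded}
\{g\in G:d(gx_0,x_0)\leqslant R\}\subseteq(SV)^m.
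\end{equation}
The other ingredient is the interchange of limits in reflexive spaces, which goes back to A. Grothendieck. For the unitary representations of $G$, see R. Barritault, C. Jahel and M. Joseph \cite{BJJ}.

\begin{proof}[Proof of Theorem \ref{intro:fixed}]
Write the action on $E$ as $\alpha(g)\xi=\pi(g)\xi+b(g)$. By continuity, $\norm{\pi(g)}$ and $\norm{b(g)}$ are bounded on some identity neighbourhood. They are therefore bounded on each of the sets in \eqref{bounded}.

In particular, $G_{\{x_0\}}$ has bounded orbits and acts isometrically for an equivalent norm. By the Ryll-Nardzewski theorem \cite{ryll} it fixes a point, which we take as the origin. Then $F(gx_0)=b(g)$ defines a map $F\colon\Q\U\to E$ that is bounded on bounded sets and satisfies $F(gy)=\alpha(g)F(y)$. From now on, all finite sets $A$ are assumed to contain $x_0$, so that $b$ vanishes on $G_A$.

Let $D\subseteq E^*$ consist of the functionals that are $\pi[G_A]$-invariant for some finite $A$. This is a linear space preserved by every $\pi(g)^*$. It also separates the points of $E$. Indeed, given $\xi\neq0$, pick $\eta$ with $\eta(\xi)=1$, and then $A$ with $\eta(\pi(g)\xi)\geqslant\frac12$ for all $g\in G_A$. By the Ryll-Nardzewski theorem, the closed convex hull of the bounded set $\{\pi(g)^*\eta:g\in G_A\}$ contains an invariant functional, and its value at $\xi$ is at least $\frac12$.

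Say that $y\in\Q\U$ is {\em generic over $A$} if $d(y,a)+d(y,a')>d(a,a')$ for all $a,a'\in A$. We claim that, if $\eta$ is $\pi[G_A]$-invariant, then $\eta(F(y))$ has the same value for all $y$ generic over $A$.

By invariance, $\eta(F(y))$ depends only on the function $p=d(y,\cdot)$ on $A$, so we may denote it by $h(p)$. The functions arising from generic points are the $p\colon A\to\Q$ with
$$
|p(a)-p(a')|\leqslant d(a,a')<p(a)+p(a')\qquad(a,a'\in A).
$$
This set is closed under rational convex combinations, and along any segment the strict inequalities hold with a uniform margin. By subdividing the segment, it is enough to show that $h(p)=h(q)$ when $p\neq q$ and, for some rational $\eps>0$,
$$
|p(a)-q(a)|\leqslant\eps,\qquad r(a)+r'(a')\geqslant d(a,a')+\eps
$$
for all $a,a'\in A$ and $r,r'\in\{p,q\}$.

Give $A\times\N$ the metric $d(a,a')+\eps\mathbf 1_{\{i\neq i'\}}$. For $j\in\N$, let $f_j(a,i)=p(a)$ if $i\leqslant j$, and $f_j(a,i)=q(a)$ if $i>j$. The displayed inequalities show that
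$$
|f_j(u)-f_j(v)|\leqslant d(u,v)\leqslant f_j(u)+f_j(v)\qquad(u,v\in A\times\N).
$$
We can thus adjoin points $y_j$ with $d(y_j,\cdot)=f_j$ and $d(y_j,y_k)=\norm{f_j-f_k}_\infty$. This gives a bounded countable metric space with rational distances, which we regard as a subset of $\Q\U$. Choose $g_i\in G$ with $g_i(a,i)=a$ for all $a\in A$. Then
$$
(\pi(g_i)^*\eta)(F(y_j))+\eta(b(g_i))=\eta(F(g_iy_j))=
\begin{cases}h(p)&\text{if }i\leqslant j,\\ h(q)&\text{if }i>j.\end{cases}
$$
The sequences $(F(y_j))$, $(\pi(g_i)^*\eta)$ and $(\eta(b(g_i)))$ are bounded. Along weakly convergent subsequences, the two iterated limits of the left-hand side agree. So $h(p)=h(q)$, which proves the claim.

For $\eta\in D$, let $\Lambda(\eta)$ be the common value given by the claim. A point generic over a finite set is generic over its subsets, so $\Lambda$ does not depend on the choice of $A$ and is linear. A point $y$ with $d(y,a)=d(x_0,a)+1$ for all $a\in A$ is generic over $A$. Hence
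$$
|\Lambda(\eta)|\leqslant\norm\eta\sup_{d(y,x_0)=1}\norm{F(y)}.
$$
By the Hahn--Banach theorem and reflexivity, there is $\zeta\in E$ with $\eta(\zeta)=\Lambda(\eta)$ for all $\eta\in D$.

Finally, let $g\in G$ and $\eta\in D$. Choose $A$ so that both $\eta$ and $\pi(g)^*\eta$ are $\pi[G_A]$-invariant, and let $y$ be generic over $A\cup g\inv A$. Then $y$ and $gy$ are both generic over $A$, so
$$
\eta(\alpha(g)\zeta)=(\pi(g)^*\eta)(F(y))+\eta(b(g))=\eta(F(gy))=\eta(\zeta).
$$
As $D$ separates points, $\alpha(g)\zeta=\zeta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMM} I. Aharoni, B. Maurey and B. S. Mityagin, {\em Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces}, Israel J. Math. 52 (1985).

\bibitem{BRS} U. Bader, C. Rosendal and R. Sauer, {\em On the cohomology of weakly almost periodic group representations}, J. Topol. Anal. 6 (2014).

\bibitem{BJJ} R. Barritault, C. Jahel and M. Joseph, {\em Unitary representations of the isometry groups of Urysohn spaces}, arXiv:2410.01725.

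\bibitem{beauzamy} B. Beauzamy, {\em Espaces d'interpolation r\'eels: topologie et g\'eom\'etrie}, Lecture Notes in Math. 666, Springer, 1978.

\bibitem{BBF} I. Ben Yaacov, A. Berenstein and S. Ferri, {\em Reflexive representability and stable metrics}, Math. Z. 267 (2011).

\bibitem{BL} Y. Benyamini and J. Lindenstrauss, {\em Geometric nonlinear functional analysis, Vol. 1}, Amer. Math. Soc., 2000.

\bibitem{braga} B. M. Braga, {\em Asymptotic structure and coarse Lipschitz geometry of Banach spaces}, arXiv:1604.08661.

\bibitem{braga-swift} B. M. Braga and A. Swift, {\em Coarse embeddings into superstable spaces}, arXiv:1704.04468.

\bibitem{cheng-liu} L. Cheng and C. Liu, {\em A coarsely and uniformly universal Banach space with finite cotype}, arXiv:2612.09743.

\bibitem{DFJP} W. J. Davis, T. Figiel, W. B. Johnson and A. Pe\l czy\'nski, {\em Factoring weakly compact operators}, J. Funct. Anal. 17 (1974).

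\bibitem{ferenczi} V. Ferenczi, {\em A uniformly convex hereditarily indecomposable Banach space}, Israel J. Math. 102 (1997).

\bibitem{FJT} T. Figiel, W. B. Johnson and L. Tzafriri, {\em On Banach lattices and spaces having local unconditional structure, with applications to Lorentz function spaces}, J. Approx. Theory 13 (1975).

\bibitem{GM} W. T. Gowers and B. Maurey, {\em The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993).

\bibitem{kalton} N. J. Kalton, {\em Coarse and uniform embeddings into reflexive spaces}, Q. J. Math. 58 (2007).

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, {\em Classical Banach spaces II}, Springer, 1979.

\bibitem{mendel-naor} M. Mendel and A. Naor, {\em Metric cotype}, Ann. of Math. 168 (2008).

\bibitem{naor} A. Naor, {\em Uniform nonextendability from nets}, C. R. Math. Acad. Sci. Paris 353 (2015).

\bibitem{randrianarivony} N. L. Randrianarivony, {\em Characterization of quasi-Banach spaces which coarsely embed into a Hilbert space}, Proc. Amer. Math. Soc. 134 (2006).

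\bibitem{raynaud} Y. Raynaud, {\em Espaces de Banach superstables, distances stables et hom\'eomorphismes uniformes}, Israel J. Math. 44 (1983).

\bibitem{ribe} M. Ribe, {\em On uniformly homeomorphic normed spaces}, Ark. Mat. 14 (1976).

\bibitem{rosendal} C. Rosendal, {\em Equivariant geometry of Banach spaces and topological groups}, Forum Math. Sigma 5 (2017), e22; arXiv:1610.01070.

\bibitem{rosendal-book} C. Rosendal, {\em Coarse geometry of topological groups}, Cambridge Tracts in Math. 223, Cambridge Univ. Press, 2021.

\bibitem{ryll} C. Ryll-Nardzewski, {\em Generalized random ergodic theorems and weakly almost periodic functions}, Bull. Acad. Polon. Sci. 10 (1962).

\end{thebibliography}

\end{document}
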